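\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eg}{\operatorname{eg}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\begin{center}
{\large\bf Graph Isomorphism for Genus $g$ Reduces to Size $O(g)$ in Linear Time}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
From two graphs of Euler genus at most $g$ we compute, in linear time, two graphs with $O(g+1)$ vertices and edges that are isomorphic if and only if the given graphs are. The constants do not depend on $g$, and the algorithm receives neither $g$ nor an embedding.

Isomorphism of $n$-vertex graphs of Euler genus $g\ge2$ can therefore be decided in time $O(n)+2^{O(\log^3 g)}$. This improves Kawarabayashi's bound $f(g)\,n$, where $f$ is not explicit, and Neuen's bounds $2^{O(g^4\log g)}n^{O(1)}$ and $n^{(\log g)^{O(1)}}$. The dependence on $g$ can be made polynomial if and only if graph isomorphism is in P.

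The proof uses compactness, so the absolute constants are not explicit.
\end{abstract}

\section{Introduction}

\subsection{The Graph Isomorphism Problem}

Whether isomorphism of graphs can be decided in polynomial time is a long-standing question. Babai \cite{babai} gave a quasipolynomial algorithm, and Helfgott \cite{helf} bounded its running time by $2^{O(\log^3 n)}$. A recent preprint of Hajiaghayi and JafariRaviz \cite{HJ} states the bound $n^{O(\log n)}$.

Much faster algorithms exist for restricted classes. Hopcroft and Wong \cite{HW} achieved linear time for planar graphs. Kawarabayashi, Mohar, Nedela and Zeman \cite{KMNZ} extended their method to maps on a fixed surface, where the embedding is part of the input and must be preserved. For $K_h$-minor-free graphs, Lokshtanov, Pilipczuk, Pilipczuk and Saurabh \cite{LPPS} obtained time $f(h)\,n^{O(1)}$.

\subsection{Bounded Genus Graphs}

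The first algorithms for graphs of Euler genus $g$, due to Filotti and Mayer \cite{FM} and Miller \cite{miller}, take time $n^{O(g)}$. Three incomparable improvements are known. Kawarabayashi \cite{K} obtained $f(g)\,n$, with no explicit bound on $f$. Neuen obtained $n^{(\log g)^{O(1)}}$ in \cite{N1} and $2^{O(g^4\log g)}n^{O(1)}$ in \cite{N2}; both results extend to $K_{3,h}$-minor-free graphs. To our knowledge, no algorithm running in time $2^{O(g)}n^{O(1)}$ was known.

An approach through embeddings meets two obstacles. A 3-connected graph can have exponentially many embeddings in one surface, so isomorphisms need not preserve the embedding that one finds. Moreover, computing the genus is NP-hard. Our algorithm uses no embedding of its input.

\subsection{Our Main Result}

We work on a word RAM with $O(\log n)$-bit words and the usual arithmetic.

\begin{theorem}\label{main}
There are an absolute constant $C$ and a deterministic algorithm with the following property. Given graphs $G_1,G_2$ with $n$ vertices and $m$ edges in total, the algorithm runs in time $O(n+m)$ and outputs graphs $G_1',G_2'$ such that $G_1\cong G_2$ if and only if $G_1'\cong G_2'$. If $G_1$ and $G_2$ have Euler genus at most $g$, then $G_1'$ and $G_2'$ have at most $C(g+1)$ vertices and edges.
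\end{theorem}

In other words, graph isomorphism parameterized by Euler genus has a linear kernel that can be computed in linear time. Since $m=O(n+g)$, the algorithm of \cite{babai,helf} gives the following.

\begin{corollary}\label{cor}
For $g\ge 2$, isomorphism of graphs of Euler genus at most $g$ can be decided in time $O(n)+2^{O(\log^3 g)}$.
\end{corollary}

The running time is thus $O(n)$ even when $g$ is as large as $2^{c(\log n)^{1/3}}$, for a small constant $c>0$. The bound of \cite{HJ} would give $O(n)+g^{O(\log g)}$.

A graph with $N$ edges has Euler genus at most $N$. So, after linear-time preprocessing, the problem for genus $g$ is the general problem for graphs of size $\Theta(g)$. In particular, time $O(n)+g^{O(1)}$ is achievable if and only if graph isomorphism is in P. Our proof does not use \cite{HW}, \cite{KMNZ} or \cite{K}.

\subsection{Basic Definitions}

Graphs are simple, and $\eg$ denotes Euler genus. A \emph{dart} is an ordered pair of adjacent vertices. In a \emph{labelled graph} every vertex and every dart has a label, and isomorphisms preserve labels.

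Let $F$ be a set of vertices. Its set of neighbours outside $F$ is $N(F)$. The \emph{piece} of $F$ is the graph on $F\cup N(F)$ formed by the edges that have an end in $F$. It keeps all labels except those of the vertices of $N(F)$. We call $F$ its \emph{interior} and $N(F)$ its \emph{boundary}. The set $F$ is \emph{separated} if no vertex of $N(F)$ has the same label as a vertex of $F$. Two sets \emph{touch} if they intersect or are joined by an edge.

If $v$ has degree at most $k$, then $B_k(v)$ is the set of vertices reachable from $v$ by a path of length at most $k$ whose vertices all have degree at most $k$. Its size is bounded by a number $b_k$, and $u\in B_k(v)$ if and only if $v\in B_k(u)$. When $k$ is fixed, a vertex is \emph{low} if its degree is at most $k$. The \emph{type} of a low vertex $v$ is the isomorphism class of the piece of $B_k(v)$, rooted at $v$.

A \emph{code} for an object is a sequence of integers that determines its isomorphism class and is determined by it.

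\subsection{Known results that we use}

\begin{enumerate}
\item[(K1)] A graph with $n$ vertices and Euler genus $g$ has at most $3n+3g$ edges. If disjoint connected sets $F$ avoid a set $T$ and each has at least three neighbours in $T$, then $\sum_F(|N(F)\cap T|-2)\le 2|T|+2g$. Both facts follow from Euler's formula. Euler genus is minor-monotone and additive over components. If edge-disjoint graphs $G,G'$ share at most two vertices, then $\eg(G\cup G')\ge\eg(G)+\eg(G')$ \cite{richter}.

\item[(K2)] A graph of Euler genus $g$ can be made planar by deleting $O(\sqrt{gn})$ vertices \cite{epp}. For every $\eta>0$ there is $K$ such that one can delete at most $\eta n$ vertices from any planar graph and leave components of size at most $K$ \cite{LT}.

\item[(K3)] Consider simple random walk, started at a uniformly random vertex, in a finite planar graph of maximum degree at most $d$. The probability that it does not return within $R$ steps is at most $\phi_d(R)$, where $\phi_d(R)\to0$ as $R\to\infty$ \cite[Corollary 1.2]{BS}. Connected subgraphs of recurrent graphs are recurrent. A group acting properly and cocompactly on a recurrent graph is amenable (see \cite{LP}).

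\item[(K4)] For each $t$, finite graphs with $t$ numbered roots are well-quasi-ordered by the \emph{rooted minor} relation, in which the branch set of each root must contain the root with the same number \cite{RS}.

\item[(K5)] Let $X$ be a vertex set of a finite graph and let $v\notin X$. Among the connected sets that contain $v$, avoid $X$ and have at most $t$ neighbours, at most $4^t$ are maximal. This is the bound on important separators \cite{CLL}, in the form used in \cite{bisect}.

\item[(K6)] For every $r$ there is $c$ with the following property. If every vertex of a planar graph $G$ is within distance $r$ of a set $W$, then there is $W'\supseteq W$ with $|W'|\le c|W|$ such that every component of $G-W'$ has at most $c$ neighbours. This is the protrusion decomposition of \cite[Section 6]{meta}. (To ensure $W\subseteq W'$, add in each protrusion one bag for each vertex of $W$, and the bags at their lowest common ancestors.)

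\item[(K7)] A finite connected graph has a tree-decomposition of adhesion at most two in which no bag contains another and each torso is 3-connected, a cycle, or has at most two vertices. The graph contains a subdivision of each torso in which the original edges of the torso are kept \cite{tutte}. By Whitney's theorem, a 3-connected planar graph has a unique embedding up to reflection.

\item[(K8)] Let $L$ be an infinite, connected, locally finite graph with finitely many orbits under a group $\Gamma$ of automorphisms. Then $L$ has one, two or infinitely many ends. If it has one end, it contains infinitely many disjoint rays \cite[Proposition 5.6]{thom}, \cite[Theorem 5.1]{CLM}. If it has two, some infinite cyclic subgroup of $\Gamma$ has finitely many orbits (see \cite{MR}).

\item[(K9)] Let $\Sigma$ be a surface and let $G$ act on it properly and cocompactly, so that $O=\Sigma/G$ is a compact orbifold. If $\chi(O)>0$, the universal cover of $\Sigma$ is compact. If $\chi(O)=0$, it is the Euclidean plane or, when $O$ has boundary, a Euclidean strip, and the orbifold fundamental group acts by isometries \cite{scott}.
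\end{enumerate}

\section{Overview of our algorithm}

\subsection{The structural result and its proof technique}

Like Hopcroft and Wong \cite{HW} and the authors of \cite{KMNZ}, we shrink the graph by operations that commute with isomorphisms, and we store what is removed in labels. Their operations follow a rotation system. Ours are minor operations on the abstract graph, so the genus never increases although we know no embedding.

The operations depend on a constant $k$. They are applied at \emph{sites} of a \emph{$k$-stable} labelled graph; both terms are defined in Sections \ref{local} and \ref{periodic}. There are six kinds of sites:
\begin{itemize}
\item an edge that can be told apart from the edges next to it;
\item a small set with at most two neighbours;
\item a small set that can be replaced by a smaller one with the same symmetries, a variant of protrusion replacement \cite{meta};
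\item a vertex of a \emph{necklace};
\item a periodic closed strip;
\item a component that is a periodic torus or Klein bottle.
\end{itemize}
To see why necklaces are needed, draw the square grid diagonally on a long cylinder and give each ring its own label. Every vertex has two interchangeable neighbours in the next ring, so no edge can be singled out. However, we can merge two rings across the ring between them. This is a minor operation for either choice of direction around the cylinder, and both choices give the same graph.

\begin{theorem}\label{structure}
There are absolute constants $k\ge100$ and $\delta>0$ with the following property. If $H$ is a $k$-stable labelled graph with $n$ vertices and $\eg(H)+1\le\delta n$, then at least $\delta n$ vertices of $H$ lie in sites.
\end{theorem}

We prove this by taking a local limit of counterexamples, with $k\to\infty$. Babai \cite{babaivt} used such limits to study vertex-transitive graphs on surfaces. Our limit is an infinite planar graph whose labels are the orbits of its automorphism group (Section \ref{limit}). If it has infinitely many labels, we find a site of one of the first four kinds (Section \ref{inf}). Otherwise we find a site of one of the last two kinds (Section \ref{fin}).

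\subsection{The steps of the algorithm}

Let $H$ be the disjoint union of $G_1$ and $G_2$, initially with all labels equal. We repeat the following steps.

\medskip\noindent{\bf Step 1.} If $H$ is empty or $|E(H)|>4|V(H)|$, stop. Otherwise make $H$ $k$-stable.

\medskip\noindent{\bf Step 2.} Find all sites. If fewer than $\delta|V(H)|$ vertices lie in sites, stop.

\medskip\noindent{\bf Step 3.} Use the sites to remove a constant fraction of the vertices.

\medskip
A step is \emph{safe} if it replaces each $G_i$ by a labelled minor without changing whether $G_1\cong G_2$, or if it correctly reports that $G_1\not\cong G_2$. All our steps are safe for the same two reasons. First, every choice is governed by tables shared by $G_1$ and $G_2$, so an isomorphism of the old graphs yields one of the new graphs. Second, each old graph can be rebuilt up to isomorphism from the new graph and these tables.

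To \emph{record} some information in a label means to use a fresh label, one for each distinct record. Labels are kept in the range $O(|V(H)|)$ by radix sorting. The records in one step will have linear total length, so they can be sorted in linear time.

\section{Stable labellings and local reductions}\label{local}

In this section $k\ge100$ is fixed, and implied constants may depend on $k$. A labelled graph is \emph{$k$-stable} if vertices with the same label have the same degree, and every $u\in B_k(v)$ with the same label as $v$ has the same type as $v$.

\begin{lemma}\label{stable}
A safe linear-time step makes $H$ $k$-stable.
\end{lemma}

\begin{proof}
First record the degree of each vertex in its label. Then repeat the following. Let $U$ be the set of low vertices $v$ such that some $u\in B_k(v)$ has the same label but a different type. For all $v\in U$ simultaneously, record the type of $v$ as its new label. Stop when $U$ is empty.

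If $u$ witnesses $v\in U$, then $u\in U$ too, and the two receive different labels. Vertices with different labels never receive equal labels. So each vertex enters $U$ at most $b_k$ times. After the first pass, we need only inspect vertices joined to the previous $U$ by a path of at most $2k$ edges through low vertices. A type is a bounded tuple of labels, so equal types can be grouped in time $O(|U|)$ by bucketing one coordinate at a time in a reusable array. The total time is linear. Each new label determines the old one, so the step is safe.
\end{proof}

Let $H$ be $k$-stable. We define four kinds of sites, each with a \emph{name}.

\paragraph{Contraction sites.} The name of a dart $uv$ between low vertices is the type of $u$ with $v$ marked. The dart is a site if $u$ and $v$ have different labels and no other dart with tail $u$ or head $v$ has the same name.

\paragraph{Small sites.} These are the nonempty, connected, separated sets $F$ of at most $k$ low vertices with $|N(F)|\le2$. The name is the set of labels of the vertices of $F$.

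\paragraph{Replacement sites.} These are the connected, separated sets $F$ of at most $k$ low vertices that have a \emph{gadget}. A gadget is a labelled piece with boundary $N(F)$ and a connected interior smaller than $F$, such that
\begin{enumerate}
\item it is a minor of the piece of $F$, rooted at $N(F)$, and
\item the automorphism groups of the two pieces induce the same permutation group on $N(F)$.
\end{enumerate}
The name is again the set of labels in $F$.

\paragraph{Necklace sites.} Let $x$ be a low vertex with label $\lambda$ whose neighbours are all low. Call a neighbour of $x$ \emph{foreign} if its label is not $\lambda$. A \emph{partner} of $x$ is another vertex with label $\lambda$ that is adjacent to $x$ or to a foreign neighbour of $x$. Then $x$ is a site, with name $\lambda$, if
\begin{enumerate}
\item $x$ has a foreign neighbour, and each foreign neighbour is adjacent to exactly two vertices with label $\lambda$;
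\item $x$ has exactly two partners; and
\item for each partner $x'$, the foreign neighbours of $x$ adjacent to $x'$ have pairwise different labels.
\end{enumerate}

\medskip
Each of these conditions concerns a bounded neighbourhood, and gadgets can be found by exhaustive search. So all these sites can be listed in linear time.

\begin{lemma}\label{reduce}
If $s$ vertices lie in sites of one of these four kinds, then a safe linear-time step removes $\Omega(s)$ vertices.
\end{lemma}

\begin{proof}
We first select sites that do not interfere, by choosing a set of names as in Je\.z's recompression \cite{jez}. Each site has a bounded set of \emph{rival} names.
\begin{itemize}
\item For a contraction site, these are the names of the other contraction sites sharing a vertex with it.
\item For a small or replacement site, they are the names of the other sites of its kind that touch it.
\item For a necklace site $x$, they are the labels other than $\lambda$ of the low vertices within distance two of $x$.
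\end{itemize}
No site has its own name as a rival. For small and replacement sites, this is because two sites with the same name are components of the same induced subgraph.

Given a set of names, select each site whose name is in the set and whose rival names are not. A uniformly random set selects each site with probability $\Omega(1)$. The method of conditional expectations finds, in linear time, a set that selects $\Omega(s)$ sites. We reduce all selected sites simultaneously.

\emph{Contraction sites.} The selected edges form a matching, and we contract them. We use the following bookkeeping whenever we merge sets whose vertices have pairwise different labels. Each new vertex records the labelled subgraph induced by its set. Each dart records the old darts that it replaces, each given by the labels of its two ends and the labels of its two directions. A vertex of a merged set is identified by its label, so the old graph can be rebuilt.

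\emph{Small sites.} Delete each selected $F$, and compute the code of its piece for each ordering of $N(F)$. If $N(F)=\{u,v\}$, add the edge $uv$ if it is absent. Each such dart records its old label, if any, and the multiset of codes of the pieces deleted between its ends, with the boundary ordered as the dart. If $N(F)=\{u\}$, then $u$ records its old label and the multiset of codes of the pieces deleted at $u$. For the sets with $N(F)=\emptyset$, compare the multisets of codes in $G_1$ and $G_2$, and report non-isomorphism if they differ. The result is a minor from which the old graph can be rebuilt.

\emph{Replacement sites.} For each isomorphism class of selected pieces, fix one model and one gadget for it, with fresh labels. Replace each selected piece by the gadget, using any isomorphism from the model. Two such isomorphisms differ by an automorphism of the model, whose action on the boundary extends to the gadget. So the result does not depend on the choice, up to isomorphism. The interiors of the gadgets are the components of the freshly labelled vertices, and the same argument in reverse rebuilds the old graph. The selected sites do not touch, so the result is a minor.

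\emph{Necklace sites.} By stability, the partners of a site have the same type as it. They are therefore sites with the same name and the same rival names. So the selected sites form disjoint cycles under the partner relation. For selected partners $x,x'$, let $A_{xx'}$ be their set of common foreign neighbours. These sets are pairwise disjoint and contain no selected site.

Merge each $A_{xx'}$ into one vertex $a_{xx'}$, which is a new vertex if the set is empty. Replace each selected $x$, with partners $x'$ and $x''$, by an edge $a_{xx'}a_{xx''}$. The dart of this edge leaving $a_{xx'}$ also records the label of $x$ and the labelled edges from $x$ to $A_{xx'}\cup\{x'\}$. The old graph can be rebuilt from these records.

To see that the result is a minor, orient each cycle arbitrarily and write $x^+$ for the successor of $x$. Contracting each connected set $\{x\}\cup A_{xx^+}$ gives exactly the new underlying graph. The number of vertices drops by $\sum|A_{xx'}|$, which is at least half the number of selected sites.

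In the first three cases, each selected site removes at least one vertex.
\end{proof}

\section{Periodic components}\label{periodic}

A \emph{template} is a piece $\hat L$ whose interior $L$ is infinite, connected and locally finite, and which has finitely many labels, with the vertex labels being the orbits on $L$ of $\Gamma=\Aut(\hat L)$. Its boundary vertices are called \emph{poles}. It is a \emph{strip} if $L$ has two ends and there are at most two poles. It is a \emph{lattice} if there are no poles and $L$ can be drawn in the plane, with finite faces, so that $\Gamma$ acts faithfully as a wallpaper group.

In this section, a ball is measured in the interior and is taken together with its piece and its centre. Let $Q$ be a finite connected set in a labelled graph. A \emph{chart} is an isomorphism from a ball of radius $\rho$ in $L$ to a ball of radius $\rho$ in $Q$. We say that $Q$ is \emph{$\rho$-locally} $\hat L$ if every vertex of $Q$ is the centre of the image of a chart. The next two lemmas are effective forms of local-to-global rigidity; compare \cite{dlST}.

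Fix $r$. By K\H{o}nig's lemma, if $\rho$ is large enough, every isomorphism between two balls of radius $\rho/2$ in $L$ agrees with an automorphism on the concentric ball of radius $r$. For $Q$ that is $\rho$-locally $\hat L$, this has two consequences.
\begin{enumerate}
\item[(C1)] If a chart $\varphi$ is centred at $x$ and $y$ is within distance $\rho/2$ of $x$, then some chart centred at $y$ agrees with $\varphi$ on the $r$-ball about $y$.
\item[(C2)] If charts $\varphi,\psi$ centred at $x,y$ satisfy $\varphi(x)=\psi(y)$, then some $\gamma\in\Gamma$ satisfies $\gamma x=y$ and $\psi\gamma=\varphi$ on the $r$-ball about $x$.
\end{enumerate}
For (C1), take any chart whose image is centred at $\varphi(y)$ and correct it by an automorphism.

\begin{lemma}\label{strip}
For every strip $\hat L$ there are $\rho$ and $c$ such that the following holds for every $Q$ that is $\rho$-locally $\hat L$. We have $|N(Q)|\le2$, every sphere in $Q$ has at most $c$ vertices, and the automorphisms of the piece of $Q$ that fix $N(Q)$ pointwise have at most $c$ orbits on $Q$.
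\end{lemma}

\begin{proof}
By (K8), we can partition $L$ into finite sets $S_j=\tau^jS_0$, $j\in\mathbb Z$, where $\tau\in\Gamma$ fixes the poles and every edge of $L$ lies in some $S_j\cup S_{j+1}$. Each pole has a neighbour in each $S_j$. Let $d$ bound the diameter of $S_j\cup S_{j+1}$ in $L$. Choose constants $d\ll s\ll s'\ll r'\ll r\ll\rho$.

Let $q\in Q$. Start with a chart that sends a centre in $S_0$ to $q$, and apply (C1) repeatedly in both directions. This gives a map $\Phi$ from $\hat L$ onto the piece of $Q$ that agrees with a chart on every ball of radius $r'$. So $N(Q)$ is the image of the poles. Geodesics lift, so each sphere about $q$ lies in the image of a sphere of $L$. The distance from the centre to $S_j$ increases strictly with $|j|$ on each side. Hence a sphere of $L$ meets $O(d)$ of the sets $S_j$ and has bounded size.

Let $I_m=S_{-m}\cup\dots\cup S_m$, and take $m$ maximal such that $\Phi$ is injective on $I_m$. Since $\Phi$ is injective on $r'$-balls, $m\gg s'$. By symmetry we may assume that $\Phi(x)=\Phi(y)$ for some $x\in S_{m+1}$ and $y\in I_{m+1}\setminus\{x\}$. These two vertices are more than $r'$ apart. By (C1) and (C2), there is $\gamma\in\Gamma$ with $\gamma x=y$ and $\Phi\gamma=\Phi$ on the $r'$-ball about $x$.

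Take $w\in S_{m+1-s}$. Then $\gamma w\ne w$, since $x$ and $y$ are far apart. As $\Phi(\gamma w)=\Phi(w)$, we get $\gamma w\notin I_m$. So $y$ is within distance $O(ds)$ of an end of $I_m$. This must be the left end, and $\gamma w$ lies to the left of $y$. Since $w$ lies to the left of $x$, the automorphism $\gamma$ fixes both ends of $L$. Consequently $\gamma$ maps $S_{m+s'}$ into $I_m$, and $\gamma^{-1}$ maps $S_{-m-s'}$ into $I_m$. Thus $\Phi(I_{m+s'-1})$ is closed under taking neighbours in $Q$, and it equals $Q$.

So the piece of $Q$, rooted at $q$, consists of a copy of $I_m$ with the poles, rooted in $S_0$, together with boundedly many further vertices and edges at the two ends. The number $|Q|$ determines $m$ up to a bounded error. Hence only boundedly many rooted isomorphism classes arise as $q$ varies, also when $N(Q)$ is ordered.
\end{proof}

\begin{lemma}\label{lattice}
For every lattice $\hat L$ there is $\rho=\rho(\hat L)$ such that a code for a graph $Q$ that is $\rho$-locally $\hat L$ can be computed in time $O(|Q|)$.
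\end{lemma}

\begin{proof}
Take $r$ larger than the face lengths, and so large that only the identity fixes a ball of radius $r-1$ pointwise. Call the restriction of a chart to its central $r$-ball a \emph{germ}. By (C1) and (C2), a germ has a unique continuation along each edge. Continuing around a face returns the same germ, since all the germs on the way are restrictions of one chart. The plane is simply connected, so each germ extends to a covering $\Phi:L\to Q$.

By (C2) and uniqueness, the group $\Delta=\{\gamma\in\Gamma:\Phi\gamma=\Phi\}$ is transitive on every fibre, so $Q\cong L/\Delta$. For the same reason, any two coverings of $Q$ obtained in this way differ by an element of $\Gamma$. So the conjugacy class of $\Delta$ in $\Gamma$ is a complete isomorphism invariant of $Q$.

Let $T\cong\mathbb Z^2$ be the translation subgroup of $\Gamma$. Represent each element of $\Gamma$ by its coset of $T$ and an integer vector. A breadth-first search of $Q$ assigns to each vertex a lift and a germ. Each non-tree edge yields an element of $\Delta$, and these elements generate $\Delta$. From them we obtain a representative in $\Delta$ of each coset of $T$ that $\Delta$ meets, and $O(|Q|)$ Schreier generators of $\Delta\cap T$. We insert the latter one at a time into a basis in Hermite normal form. A membership test takes constant time. The basis changes $O(\log|Q|)$ times, and each change costs one Euclidean algorithm.

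A subgroup of finite index in $\Gamma$ has a normal form consisting of $O(1)$ integers. It lists the Hermite basis of the intersection with $T$ and, for each coset of $T$ that the subgroup meets, a representative reduced modulo this basis. Every conjugate of $\Delta$ has the form $\gamma^{-1}\Delta\gamma$, where $\gamma$ sends a fixed vertex of $L$ to one of the $|Q|$ lifts. There are $O(|Q|)$ such $\gamma$. Only $O(1)$ intersections with $T$ occur, so after precomputing their bases each normal form takes constant time. The least normal form is the code.
\end{proof}

There are countably many lattices up to isomorphism and renaming of labels. Fix an enumeration $M_1,M_2,\dots$ of them. We can now define the last two kinds of sites.

\paragraph{Strip sites.} Let $j\le k$, and let $Q$ be a component of the subgraph of $H$ induced by the vertices of degree at most $j$. Then $Q$ is a site, with threshold $j$, if it satisfies the conclusion of Lemma \ref{strip} with $c=k$.

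\paragraph{Lattice sites.} A component of $H$ is a site if, after a bijective renaming of its labels, it is $\rho(M_i)$-locally $M_i$ for some $i\le k$.

\begin{lemma}\label{closed}
For fixed $k$, the strip and lattice sites can be found in linear time. A safe linear-time step removes all lattice sites, or all strip sites with a given threshold.
\end{lemma}

\begin{proof}
For a lattice site, try all $i\le k$ and all renamings; there are boundedly many. The code consists of the least pair that succeeds, followed by the code of Lemma \ref{lattice}.

For a candidate strip site $Q$, fix an ordering of $N(Q)$ and a root $q\in Q$, and suppose that the spheres about $q$ have size at most $k$. Given an ordering of each sphere, list for each sphere its labels, its internal edges, and its edges to the previous sphere and to $N(Q)$. The lexicographically least such list is a code for $(Q,q)$. It is found in time $O(|Q|)$ by keeping, at each sphere, the orderings that attain the least prefix.

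Compute these rooted codes for all $q$ within distance $k$ of an arbitrary vertex of $Q$. Reject $Q$ if a sphere is too large or if more than $k$ codes appear. Otherwise, for some $a<k$ the balls of radii $a$ and $a+1$ give the same set of codes. The vertices with these codes are then closed under taking neighbours, so every orbit has been seen and $Q$ is a site. The least rooted code is a code for the piece of $Q$ with its ordered boundary.

In both cases the sites do not touch one another. We remove them exactly as we removed small sites in Lemma \ref{reduce}.
\end{proof}

\section{The limit graph}\label{limit}

We begin the proof of Theorem \ref{structure} by describing a typical vertex in a graph of small genus.

\begin{lemma}\label{typical}
For every $i$ there are $D_i,K_i,R_i$ and $\varepsilon_i>0$ with the following property. If $H$ has $n$ vertices and $\eg(H)+1\le\varepsilon_in$, then all but $2^{-i}n$ of the vertices $v$ of degree at most $i$ satisfy the following.
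\begin{enumerate}
\item[(a)] The set $B_i(v)$ has at most two neighbours of degree greater than $D_i$. The subgraph induced by $B_i(v)$, together with the edges to these neighbours, is planar.
\item[(b)] The vertex $v$ lies in a connected set $F$ of at most $K_i$ vertices, each of degree at most $K_i$, such that $|N(F)|\le2+|F|/i$.
\item[(c)] Let $d\le i$, and let $u\in B_i(v)$ have degree at most $d$. In the subgraph induced by the vertices of degree at most $d$, simple random walk from $u$ returns within $R_i$ steps with probability at least $1-1/i$. (At an isolated vertex the walk stays put.)
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=\eg(H)$. We may assume that $H$ has at most $4n$ edges. We show that each condition fails for an arbitrarily small fraction of the vertices.

(a) Let $T$ be the set of vertices of degree greater than $D_i\ge i$, so $|T|\le8n/D_i$. Consider a family of disjoint sets $B_i(v)$ violating (a). By (K1), at most $2|T|+2g$ of them have three or more neighbours in $T$. Each of the others gives a nonplanar graph that meets the rest in at most two vertices, so there are at most $g$ of these. Each $B_i(v)$ meets $B_i(u)$ for at most $b_i^2$ vertices $u$. Hence (a) fails at most $b_i^2(2|T|+3g)$ times.

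(b) Let $\eta>0$. By (K2), if $K_i$ is large and $\varepsilon_i$ is small, there is a set $S$ of at most $\eta n$ vertices that contains all vertices of degree greater than $K_i$ and leaves components of size at most $K_i$. By (K1), the components with $|N(F)|>2+|F|/i$ have at most $i(2|S|+2g)$ vertices in total.

(c) Delete $O(\sqrt{gn})$ vertices to make $H$ planar. By (K3) and Markov's inequality, for large $R_i$ only a small fraction of the vertices $u$ have a low return probability in what remains. If $\varepsilon_i$ is then chosen small, few vertices $u$ can reach a neighbour of a deleted vertex within $R_i$ steps through vertices of degree at most $i$. For all other $u$, the deletion does not affect the walk. Each exceptional $u$ lies in $B_i(v)$ for at most $b_i$ vertices $v$.
\end{proof}

Suppose that Theorem \ref{structure} is false. Then for each $k\ge100$ there is a counterexample $H_k$ with $\delta$ as small as we like. At most $8\%$ of its vertices have degree greater than $100$. So we can choose a vertex $v_k$ of degree at most $100$ that satisfies (a)--(c) for all $100\le i\le k$, and such that no site of $H_k$ meets $B_k(v_k)$.

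By a diagonal argument, pass to a subsequence along which the nested rooted pieces of the sets $B_i(v_k)$ are eventually constant, up to renaming labels. Their union is a piece $\hat L$, whose interior $L$ is the union of the sets $B_i$. The graph $L$ is connected and locally finite. We call the boundary vertices \emph{poles}; their degrees in $H_k$ tend to infinity. Every finite part of $\hat L$ occurs around $v_k$ in $H_k$ for all large $k$ in the subsequence, with the same equalities between labels. Neighbours and degrees are taken in $\hat L$ from now on, and $\Gamma=\Aut(\hat L)$.

Conditions (a)--(c) give the following.
\begin{enumerate}
\item[(L1)] There are at most two poles, and every finite subgraph of $\hat L$ is planar.
\item[(L2)] For every $i$ there is a nonempty finite connected $F\subseteq L$ with $|N(F)|\le2+|F|/i$.
\item[(L3)] Every connected subgraph of $L$ whose vertices have bounded degree in $\hat L$ is recurrent.
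\end{enumerate}
Two vertices of $L$ with the same label have the same type in $H_k$ for large $k$, by stability. Labels determine degrees, so these isomorphisms do not confuse poles with vertices of $L$. K\H{o}nig's lemma now gives:
\begin{enumerate}
\item[(L4)] Two vertices of $L$ have the same label if and only if they lie in the same orbit of $\Gamma$.
\end{enumerate}
Likewise, two darts of $L$ in different orbits have different names in $H_k$ for large $k$. So a dart $uv$ of $L$ becomes a contraction site if its ends have different labels and it is fixed by the stabilizers of both $u$ and $v$. We call such a dart a contraction site of $L$. We define small, replacement and necklace sites of $L$ by dropping the bounds that involve $k$. Each of them becomes a site of $H_k$ inside $B_k(v_k)$ for large $k$. Hence:
\begin{enumerate}
\item[(L5)] $L$ has no contraction, small, replacement or necklace site.
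\end{enumerate}
In particular $L$ is infinite, since otherwise it would itself be a small site.

Call $L$ \emph{thin} if, for some $t$, it contains arbitrarily large finite connected sets with at most $t$ neighbours.

By (L1) and compactness, we can fix a rotation at each vertex of $L$ so that, on every finite subgraph of $\hat L$, these rotations come from a planar embedding. An edge $uv$ of $L$ is \emph{rigid} if neither end is adjacent to a pole, and every $\gamma\in\Gamma$ either preserves the rotations at both $u$ and $v$ or reverses both. The set of rigid edges is invariant under $\Gamma$.

\begin{lemma}\label{rigid}
If $L$ is not thin, then for every $r$ there is a vertex $o$ such that every edge with an end within distance $r$ of $o$ in $L$ is rigid. Moreover, every vertex of $L$ has degree at least three.
\end{lemma}

\begin{proof}
First, every nonempty finite connected set has at least three neighbours. Otherwise take a maximal counterexample $F$, which exists because $L$ is not thin. Suppose that an image $F'\ne F$ of $F$ under $\Gamma$ touches $F$. Then each of the two contains a neighbour of the other. So $F\cup F'$ has at most two neighbours, against maximality. By (L4), it follows that $F$ is separated, and so it is a small site. This contradicts (L5).

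By (K1), a finite set with at most $t$ neighbours therefore has at most $2t$ components. Since $L$ is not thin, its size is bounded in terms of $t$.

Take $F$ from (L2), and let $X=N(F)$. Then $|F|\ge i|X|/3$. Below, implied constants may depend on $L$ and $r$ but not on $i$. Apply (K7) to the piece $G$ of $F$. For each vertex of $X$, mark one node whose bag contains it. Every leaf is marked, since the private vertices of an unmarked leaf would form a subset of $F$ with at most two neighbours. So the tree is a union of $O(|X|)$ paths whose inner nodes are unmarked and have degree two. Consider the vertices in the inner bags of such a path, other than those in its first and last adhesion sets. They lie in $F$ and have at most four neighbours, so there are $O(1)$ of them. Thus the union $W$ of $X$ and all adhesion sets has size $O(|X|)$.

Suppose that every vertex of $G$ is within distance $r+2$ of $W$, and take $W'$ from (K6). The components of $G-W'$ lie in $F$, and each has at least three and at most $O(1)$ neighbours. So there are $O(|X|)$ of them, each of bounded size. This gives $|F|=O(|X|)$, which is false for large $i$.

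Hence some $o\in F$ has distance more than $r+2$ from $W$. Let $uv$ be an edge with an end within distance $r$ of $o$. Neither end is adjacent to a pole. Both ends lie in just one bag, the same for both, and have degree at least three. So the torso of that bag is 3-connected and contains all their edges. Apply Whitney's theorem to a subdivision of this torso and to its image under $\gamma$. This shows that $uv$ is rigid.
\end{proof}

Let $r\ge1$, and take $o$ as in Lemma \ref{rigid}. Let $Z$ be the component containing $o$ of the subgraph induced by the vertices whose labels occur within distance $r$ of $o$. By (L4), all edges of $Z$ are rigid. As $Z$ is connected, every automorphism that maps $Z$ to itself either preserves all its rotations or reverses all of them. Let $G_0$ be the group that these automorphisms induce on $Z$.

An element of $G_0$ that fixes $o$ and its neighbours preserves the rotations, and so it is trivial. Thus $G_0$ acts properly. Its orbits on $Z$ are the label classes in $Z$, of which there are finitely many.

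Thicken $Z$ to a ribbon graph using the rotations, and cap each compact boundary circle with a disc. We obtain a surface $\Sigma$ of genus zero, possibly with non-compact boundary lines. The group $G_0$ acts on it properly and cocompactly. Let $O=\Sigma/G_0$.

\begin{lemma}\label{euler}
The orbifold Euler characteristic of $O$ is nonnegative.
\end{lemma}

\begin{proof}
If $Z$ is finite, then $\Sigma$ is a sphere and the claim is clear. Otherwise take an invariant triangulation in which the stabilizer of each cell fixes it pointwise. Then $\chi(O)=\sum_\sigma(-1)^{\dim\sigma}/|\mathrm{Stab}(\sigma)|$, summed over representatives of the orbits of cells. By (L3) and (K3), the group $G_0$ is amenable. Let $D$ be a finite subcomplex whose translates cover $\Sigma$, and let $Y=AD$, where $A$ runs through a right F\o lner sequence of $G_0$.

The complex $Y$ has $|A|/|\mathrm{Stab}(\sigma)|+o(|A|)$ cells in the orbit of $\sigma$. So $\chi(Y)=\chi(O)|A|+o(|A|)$. Since the genus is zero, $-\chi(Y)$ is at most the number of boundary circles of a regular neighbourhood of $Y$. The surface $\Sigma$ has no compact boundary component, so each such circle passes a cell of $Y$ that lies on a triangle outside $Y$. There are $o(|A|)$ such cells, and each accounts for $O(1)$ circles. Hence $\chi(O)\ge0$.
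\end{proof}

\section{The Case of Infinitely Many Labels}\label{inf}

Suppose that the vertices of $L$ have infinitely many labels. By (L4), the quotient graph $L/\Gamma$ is infinite, connected and locally finite, and its paths lift to $L$ from any starting vertex. The next two lemmas show that this case cannot occur.

\begin{lemma}\label{notthin}
$L$ is not thin.
\end{lemma}

\begin{proof}
Suppose that there are arbitrarily large finite connected sets $P$ with at most $t$ neighbours. Fix one, and let $\Lambda$ be its set of labels. Consider the connected sets with labels in $\Lambda$ and at most $t$ neighbours.

Every vertex with a label in $\Lambda$ has a path in $L$ of length at most $|\Lambda|$ to a vertex with a label outside $\Lambda$. So every vertex of such a set is within distance $|\Lambda|$ of one of its at most $t$ neighbours in $L$. Only finitely many labels, and hence bounded degrees, occur on these paths. Thus these sets have bounded size. Following \cite{bisect}, call the maximal ones \emph{chips}. By (K5), each vertex lies in at most $4^t$ chips.

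Let $S$ be the union of the sets $N(C')$ over all chips $C'$. It is invariant under $\Gamma$. Let $C\supseteq P$ be a chip. Any other chip with a neighbour in $C$ is connected and not contained in $C$, so it contains a vertex of $N(C)$. There are at most $t4^t$ such chips, and so $|C\cap S|\le t^24^t$. Put $t'=t+t^24^t$.

The components of $C\setminus S$ have all their neighbours in $(C\cap S)\cup N(C)$, a subset of $S$ of size at most $t'$. They are separated, because $S$ is invariant. By (L5), each has at least three neighbours, so by (K1) there are at most $2t'$ of them. One of them has at least $(|P|-t')/(2t')$ vertices.

We obtain connected separated sets $F_1,F_2,\dots$ of strictly increasing size, each with at most $t'$ neighbours. Number the boundary of each. Passing to a subsequence, we may assume that the boundaries have the same size and that the automorphisms of the pieces induce the same permutation group on them. By (K4), there are $a<b$ such that the piece of $F_a$ is a rooted minor of the piece of $F_b$. The first piece is then a gadget for $F_b$. This contradicts (L5).
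\end{proof}

\begin{lemma}\label{necklace}
$L$ has a contraction site or a necklace site.
\end{lemma}

\begin{proof}
By Lemma \ref{notthin}, we can construct $o$, $Z$, $G_0$, $\Sigma$ and $O$ as in Section \ref{limit}, with $r=120$. For $i=1,\dots,11$, choose a vertex $x_i$ at distance $10i$ from $o$ whose label has distance $10i$ from that of $o$ in $L/\Gamma$. Let $K_i$ be the image in $O$ of the edges with an end within distance two of $x_i$. These edges lie in $Z$. The sets $K_i$ are connected and pairwise disjoint, and they avoid the boundary of $O$.

\medskip\noindent(1) \emph{Some $K_i$ lies inside a suborbifold $N$ that either has no singular point, or is a disc whose singular points form one or two mirror arcs.}

\medskip
Suppose not. Call cone points and corner points \emph{special}. A cone point lowers $\chi$ by at least $1/2$ and a corner point by at least $1/4$. By Lemma \ref{euler}, $O$ therefore has at most four special points and at most two mirror circles.

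Take disjoint regular neighbourhoods $N_i$ of the $K_i$. Their frontiers consist of circles and of arcs with both ends on mirrors. These curves have orbifold Euler characteristic zero, so $\chi$ is additive when we cut along them. Call a disc \emph{trivial} if it has no special point and at most one mirror arc. No trivial disc contains any $K_j$. So we can add to each $N_i$ the trivial discs cut off by its frontier, and the $N_i$ remain disjoint.

Now consider the $N_i$ and the components of their complement. Any of these parts with $\chi>0$ is a nontrivial disc. It contains a special point and has $\chi\le1/2$. So the positive values of $\chi$ sum to at most $2$. At least seven $N_i$ have no special point, and their values of $\chi$ are nonpositive multiples of $1/2$. Since $\chi(O)\ge0$, at most four of these values are negative. So at least three $N_i$ have no special point and have $\chi=0$. Each of them is an annulus, a M\"obius band, a disc with two mirror arcs, or an annulus with one mirror circle. The last possibility occurs at most twice. This proves (1).

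\medskip
Fix $i$ and $N$ as in (1), and assume that there is no contraction site. Every vertex has a neighbour with a different label, because $L/\Gamma$ is connected and infinite. If $N$ has no singular point, such an edge at $x_i$ has two ends with trivial stabilizers in $G_0$, and it is a contraction site. So $N$ is a disc with mirror arcs.

The preimage of $N$ in $\Sigma$ is a union of \emph{chambers}, each mapped homeomorphically onto $N$. Each chamber has one or two \emph{walls}, the lifts of the mirror arcs. A point on a wall lies in exactly two chambers. Its stabilizer has order two and is generated by the reflection that exchanges them. Each chamber contains exactly one vertex of each label that occurs in $N$. An edge over $K_i$ either lies in a chamber or crosses a wall at its midpoint. In the second case it joins a vertex to its mirror image.

If $x_i$ or one of its neighbours lies on no wall, let $x$ be such a vertex. Otherwise let $x=x_i$. Let $\lambda$ be the label of $x$. All edges at $x$ and at its neighbours lie over $K_i$.

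\medskip\noindent(2) \emph{Every foreign neighbour $y$ of $x$ lies on a wall whose reflection $\sigma_y$ moves $x$.}

\medskip
The dart $xy$ is not a contraction site, so the stabilizer of $x$ or of $y$ moves it. If $x$ lies on no wall, this proves (2). Otherwise $y$ lies on a wall too, by the choice of $x$. If $\sigma_y$ fixed $x$, both stabilizers would equal $\{1,\sigma_y\}$ and would fix the dart. This proves (2).

\medskip
An edge from $y$ to a vertex with label $\lambda$ lies in one of the two chambers containing $y$. So $y$ has exactly two neighbours with label $\lambda$, namely $x$ and $\sigma_yx$. A neighbour of $x$ with label $\lambda$ is also a mirror image of $x$. Thus every partner of $x$ is its reflection in a wall that avoids $x$ and belongs to a chamber containing $x$. There are at most two such walls: either $x$ lies in one chamber, or it lies in two chambers that each have at most one further wall.

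Suppose that $x$ has two partners. Then the two walls give different partners. The foreign neighbours shared with one partner lie on one wall, and so they have different labels. Hence $x$ is a necklace site.

Otherwise $x$ has exactly one partner $x'$. For every foreign neighbour $y$ of $x$, the reflection $\sigma_y$ fixes $y$ and exchanges $x$ and $x'$. These two vertices have the same degree. So they have the same neighbours apart from each other, with the same dart labels. If they are adjacent, $\sigma_y$ reverses their edge. Therefore the transposition of $x$ and $x'$ is an automorphism of $\hat L$. It fixes $o$ and its neighbours but acts nontrivially on $Z$, which is impossible.
\end{proof}

Lemma \ref{necklace} contradicts (L5).

\section{The Case of Finitely Many Labels}\label{fin}

We may now assume that $L$ has finitely many vertex labels, say $c$. By (L4), it has bounded degree and finitely many dart labels, and $\hat L$ is a template.

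\begin{lemma}\label{template}
$\hat L$ is a strip or a lattice.
\end{lemma}

\begin{proof}
Suppose first that $L$ is thin, with at most $t$ neighbours for each of its large sets. Since degrees are bounded, these sets contain arbitrarily large balls of $L$. By (L4), we can move the centres to within distance $c$ of a fixed vertex. So every finite set lies in a finite set with at most $t$ neighbours, and $L$ has no $t+1$ disjoint rays. By (K8), $L$ has exactly two ends. By (L1), $\hat L$ is a strip.

Suppose now that $L$ is not thin. Apply Lemma \ref{rigid} with $r=c$. Every label occurs within distance $c$ of $o$. So there are no poles, $Z=L$ and $G_0=\Gamma$. Since $\Sigma$ is not compact, Lemma \ref{euler} and (K9) give $\chi(O)=0$. The group $\Gamma$ is the quotient of the orbifold fundamental group of $O$ by $\pi_1(\Sigma)$. If $O$ has boundary or $\pi_1(\Sigma)$ is nontrivial, then $\Gamma$ is virtually cyclic. In that case $L$ has two ends and is thin, a contradiction. So $\Sigma$ is the plane, all faces are finite, and $\Gamma$ is a wallpaper group.
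\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $\rho$ be given by Lemma \ref{strip} or Lemma \ref{lattice}, and let $j$ be the maximum degree of a vertex of $L$. For large $k$ in our subsequence, let $Q$ be the component containing $v_k$ of the subgraph of $H_k$ induced by the vertices of degree at most $j$. The ball of radius $\rho+2c+1$ about $v_k$ in $Q$ agrees with that in $\hat L$, after renaming labels.

Let $A$ be the set of vertices reachable from $v_k$ by jumps of length at most $2c+1$ in $Q$ between vertices with the label of $v_k$. By stability, all vertices of $A$ have the same type as $v_k$. In $L$, every vertex is within distance $c$ of a vertex with that label. So a vertex of $Q$ at distance $c+1$ from a vertex of $A$ is within distance $c$ of another vertex of $A$. As $Q$ is connected, all of its vertices are within distance $c$ of $A$. Hence $Q$ is $\rho$-locally $\hat L$.

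If $\hat L$ is a strip, then $Q$ is a strip site for large $k$, by Lemma \ref{strip}. If $\hat L$ is a lattice, then $Q$ is a component of $H_k$, and it is a lattice site once $k$ exceeds the index of $\hat L$ in our enumeration. In both cases $v_k$ lies in a site, contrary to its choice.
\end{proof}

\section{Final Remarks and Correctness of our Algorithm}

We now prove Theorem \ref{main}. Run Steps 1--3 with $k$ and $\delta$ from Theorem \ref{structure}.

\paragraph{Correctness.} By Lemmas \ref{stable}, \ref{reduce} and \ref{closed}, every step is safe. If a step reports non-isomorphism, we output a fixed pair of non-isomorphic graphs.

\paragraph{Time complexity.} There are six kinds of sites and at most $k+1$ thresholds. In Step 3 we use the kind, and for strip sites the threshold, that covers the most vertices. By Lemmas \ref{reduce} and \ref{closed}, this removes a constant fraction of the vertices. A round that passes the test in Step 1 has $|E(H)|\le4|V(H)|$, so it takes time $O(|V(H)|)$. These times form a geometric series, and the total is $O(n+m)$.

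\paragraph{Size of the output.} The graph $H$ is always a minor of the disjoint union of the inputs, so $\eg(H)\le2g$. If we stop in Step 1, then $|V(H)|\le6g$ by (K1). If we stop in Step 2, then $|V(H)|<(2g+1)/\delta$ by Theorem \ref{structure}. In both cases $H$ has $O(g+1)$ vertices and edges.

It remains to remove the labels. Put two new vertices on each edge to carry its dart labels, kept distinct from the vertex labels. Number the labels of both graphs jointly as $1,\dots,p$, where $p=O(g+1)$. To each graph add a path on $p$ vertices, and join every vertex with label $a$ to the $a$th vertex of the path. Subdivide every edge once. Finally, attach one triangle to each vertex of the path and a second triangle to its first vertex. The triangles identify the path and its order, and hence the labels. This takes linear time and increases the size by a constant factor. Theorem \ref{main} follows. \qed

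\paragraph{Remarks.} The algorithm is a single finite program, containing $k$, $\delta$ and descriptions of $k$ lattices. Our proof shows that suitable constants exist but does not compute them. The algorithm is correct and runs in linear time for any choice of $k\ge100$ and $\delta>0$; only the bound on the output size needs the right choice.

Unlike \cite{N1,N2}, the theorem does not extend to $K_{3,h}$-minor-free graphs, for which the limit graph need not be planar. We do not know whether isomorphism of those graphs can be decided in time $2^{(\log h)^{O(1)}}n^{O(1)}$.

\end{document}
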